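\documentclass[12pt]{amsart}
\usepackage[top=100pt,bottom=60pt,left=96pt,right=92pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tphi}{\tilde{\phi}}

\title[Intermediate Hofer growth]{On the intermediate Hofer growth of autonomous Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
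The Hofer norm of an autonomous Hamiltonian flow grows at most linearly in time, and it has been asked whether it is always either bounded or asymptotically linear. We answer this in the negative: on a linear symplectic $4$-torus there is a trigonometric polynomial whose flow has Hofer norm of order $\sqrt{t}$. The growth is read off from action coordinates on a suitably cut base. The same method yields every rational exponent between $0$ and $1$, a simply connected example, and an example with integral symplectic class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms of a symplectic manifold carries a conjugation invariant norm $\|\cdot\|$, introduced by Hofer \cite{Ho90} and shown to be nondegenerate in general by Lalonde \& McDuff \cite{LM95}. Roughly speaking, $\|\phi\|$ is the least amount of energy needed to generate $\phi$. A time independent Hamiltonian $H$ generates a one-parameter subgroup $\phi_H^t$, and a basic invariant of this subgroup is the growth of $\|\phi_H^t\|$ as $t\to\infty$.

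Since $\|\phi_H^t\|$ is subadditive in $t$, the limit of $\|\phi_H^t\|/t$ exists. If it is positive, the growth is called \emph{linear}. If it vanishes and $\|\phi_H^t\|$ is unbounded, the growth is called \emph{intermediate}. Whether intermediate growth, for instance like $\sqrt t$, can occur at all is a question going back to Polterovich \& Siburg \cite{PS00} and Polterovich \cite[Chapter 8]{Po01}; see also Polterovich \& Rosen \cite[Chapter 6]{PR14}. The assertion that it cannot is known as the \emph{growth dichotomy}.

Several results support the dichotomy. In 1990, Sikorav \cite{Si90} showed that all compactly supported autonomous flows on $\R^{2n}$ are bounded. In 2000, Polterovich \& Siburg \cite{PS00} proved the dichotomy for open surfaces of infinite area. On closed manifolds the problem is more delicate, since even Hamiltonians with displaceable support can have linear growth (Ostrover \cite{Os03}), and linear growth is generic \cite[Chapter 6]{PR14}. In 2024, Buhovsky \& Feuerstein \& Polterovich \& Shelukhin \cite{BFPS24} proved the dichotomy for the $2$-sphere. To the best of our knowledge, no autonomous flow of intermediate growth was known on any symplectic manifold.

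In this paper we construct such flows. The construction resembles one from the theory of integrable systems. Building on V\~u Ng\d{o}c \cite{VN07}, Efstathiou \& Hohloch \& Santos \cite{EHS24} study systems $(J,H)$ on $4$-manifolds where $J$ generates a circle action and the fibers may be disconnected. They separate the momentum domain into layers, cut it until an action coordinate becomes single valued, and take the image of the resulting $J$-preserving map as an invariant. The height of this image measures the area of the reduced spaces.

We also cut the base and choose an action coordinate, but for systems in which $J$ is itself multivalued. Then an arbitrarily small cut suffices, but the height of the image tends to infinity as the cut shrinks. We show that the Hofer norm is determined, up to universal constants, by the balance between the size of $H$ on the cut and the height of the image.

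\subsection{Our results}
We write $\T=\R/\Z$. The notation $f\lesssim g$ means that $f(t)\le Cg(t)$ for a constant $C$ and all large $t$, and $f\asymp g$ means $f\lesssim g\lesssim f$. Our main theorem answers the question above.

\begin{theorem}\label{t.main}
Consider $\T^4$ with coordinates $(u_1,u_2,x,y)$, the symplectic form $\omega=du_1\wedge dx+(du_2-\sqrt2\,du_1)\wedge dy$, and the Hamiltonian
\[
H=(\sin^2\pi u_1+\sin^2\pi u_2)\cos2\pi x+(\sin2\pi u_2-\sqrt2\,\sin2\pi u_1)\sin2\pi x .
\]
Then $\|\phi_H^t\|\asymp\sqrt t$. In particular, the growth dichotomy fails in dimension four, even for real analytic Hamiltonians.
\end{theorem}

Theorem \ref{t.main} is a special case of a general formula. Let $B$ be a closed, complete integral affine manifold with a primitive integral parallel vector field $v$. Let $M_B\to B$ be its standard Lagrangian torus bundle, and let $x:M_B\to\T$ be the angle conjugate to $v$ (see Section \ref{s.affine}).

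\begin{theorem}\label{t.formula}
Let $P,Q\in C^\infty(B)$ with $P\ge0$, and $H=P\cos2\pi x+Q\sin2\pi x$. Let $h(c)$ be the supremum of the lengths of the orbit segments of $v$ on which $\sqrt{P^2+Q^2}\ge c$, and set $E(t):=\inf_{c>0}\,(tc+h(c))$. Then, with a universal constant $a>0$,
\[
a\,E(t)\le\|\phi_H^t\|\le4\,E(t)\qquad\text{for all }t>0 .
\]
\end{theorem}

The proof, given in Sections \ref{s.upper} and \ref{s.lower}, has three steps:
\begin{itemize}
\item Cut out of $B$ the set where the amplitude of $H$ is less than $c$. This changes the time-$t$ map by an amount of order $tc$.
\item On the remaining set choose a single valued action coordinate, of height about $h(c)$. Its flow takes $H$ to $-H$, so the flow of $H$ becomes a commutator of norm at most of order $h(c)$.
\item Conversely, a layer of height $h(c)$ carries a large Hamiltonian without fast periodic orbits, and this is detected by a spectral invariant.
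\end{itemize}

On tori the function $E$ is a Diophantine quantity. For $n\ge2$ and $\alpha=(\alpha_2,\dots,\alpha_n)\in\R^{n-1}$, equip $\T^{2n}$ with
\begin{equation}\label{eq.omega}
\omega_\alpha:=du_1\wedge dx+\sum_{i=2}^n(du_i-\alpha_i\,du_1)\wedge dy_i .
\end{equation}
We call $\alpha$ \emph{nonresonant} if $1,\alpha_2,\dots,\alpha_n$ are linearly independent over $\Q$.

\begin{theorem}\label{t.tori}
Let $k\geq1$ be an integer, $H=(\sum_{i=1}^n\sin^2\pi u_i)^k\cos2\pi x$ on $(\T^{2n},\omega_\alpha)$, and $\theta:=(n-1)/(n-1+2k)$.
\begin{enumerate}
\item If $\alpha$ is nonresonant, then $t^\theta\lesssim\|\phi_H^t\|=o(t)$. Otherwise the growth is linear.
\item If $\alpha_i=2^{(i-1)/n}$, then $\|\phi_H^t\|\asymp t^\theta$. Thus every rational number in $]0,1[$ is the growth exponent of a trigonometric polynomial.
\item For every positive function $\gamma(t)=o(t)$ there is a nonresonant $\alpha$ with $\limsup_{t\to\infty}\|\phi_H^t\|/\gamma(t)=\infty$.
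\end{enumerate}
\end{theorem}

Theorems \ref{t.main} and \ref{t.tori} are proven in Section \ref{s.tori}. Neither the irrationality of $[\omega]$ nor the fundamental group is needed for intermediate growth:

\begin{theorem}\label{t.other}
There are smooth Hamiltonians with $\|\phi_H^t\|\asymp\sqrt t$
\begin{enumerate}
\item on a closed symplectic $6$-manifold with integral symplectic class;
\item on the K3 surface, for a suitable symplectic form.
\end{enumerate}
\end{theorem}

Finally we turn to slow growth. A \emph{Zehnder collar} is a symplectically embedded copy of $\T^{2n-1}\times\,]0,\ell[$ with a constant symplectic form, such that the last coordinate generates a flow without closed orbits. Such collars were introduced by Zehnder \cite{Ze87}, and Usher \cite{Us12} found them in many closed manifolds.

\begin{theorem}\label{t.slow}
Let $(M,\omega)$ be a closed symplectic manifold containing a Zehnder collar, for example $\T^{2n}$ with any constant symplectic form that is not a multiple of a rational one. Let $\gamma:[0,\infty[\,\to[0,\infty[$ be continuous, increasing, concave and unbounded. If $\gamma$ grows slowly enough, then $\|\phi_H^t\|\asymp\gamma(t)$ for some $H\in C^\infty(M)$. On the torus of Theorem \ref{t.main} it suffices that $\gamma(t)=t^{o(1)}$.
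\end{theorem}

For instance, $\log t$ and $\log\log t$ occur on $\T^4$. Theorems \ref{t.other} and \ref{t.slow} are proven in Section \ref{s.other}. Our method does not decide the dichotomy on $\mathbb{CP}^n$ or on the standard torus $\T^{2n}$ for $n\geq 2$.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{s.prelim} fixes conventions and states the results that we quote.
\item Section \ref{s.upper} introduces strips, cuts and heights, and proves the upper bound.
\item Section \ref{s.lower} proves the lower bounds and Theorem \ref{t.formula}.
\item Section \ref{s.tori} computes the growth on tori.
\item Section \ref{s.other} treats the remaining examples.
\end{itemize}

\section{Preliminaries}\label{s.prelim}

Throughout, $(M,\omega)$ is closed and connected, and $\omega(X_H,\cdot)=-dH$. We fix a smooth function $g:\R\to[0,1]$, compactly supported in $]0,1[$, with $g=1$ on $[\frac14,\frac34]$. Constants depending only on $g$ are called universal.

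\subsection{The Hofer norm}
Let $\osc:=\max-\min$. The \textbf{Hofer norm} of $\phi\in\Ham(M,\omega)$ is the infimum of $\int_0^1\osc G_s\,ds$ over all time dependent Hamiltonians $G$ with time-one map $\phi$. The same formula defines a conjugation invariant pseudonorm on the universal cover of $\Ham(M,\omega)$, and $\|\phi\|$ is the infimum of $\|\tphi\|$ over the lifts $\tphi$ of $\phi$. We denote by $\tphi_H^t$ the lift of $\phi_H^t$ given by the flow.

For $H,G\in C^\infty(M)$ and $t\geq0$, the following hold both in the group and in its cover, see \cite{Po01}:
\begin{gather}
\|\phi_H^t(\phi_G^t)^{-1}\|\le t\osc(H-G),\label{eq.lip}\\
\|\phi\psi\phi^{-1}\psi^{-1}\|\le2\min(\|\phi\|,\|\psi\|).\label{eq.comm}
\end{gather}
Moreover $\psi\phi_H^t\psi^{-1}=\phi^t_{H\circ\psi^{-1}}$, and $\phi_H^t\phi_G^t=\phi^t_{H+G}$ if $H$ and $G$ Poisson commute. The use of \eqref{eq.comm} to estimate Hofer norms goes back to Sikorav \cite{Si90} and Eliashberg \& Polterovich \cite{EP93}.

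\subsection{Spectral invariants}
A function $K\in C^\infty(M)$ is \textbf{slow} if all its contractible periodic orbits of period at most $1$ are constant. Up to sign conventions, the following theorem describes the spectral invariant of the fundamental class. It is the only input from Floer theory.

\begin{theorem}\label{t.spectral}
\textup{(Schwarz \cite{Sc00}, Oh \cite{Oh05}, Usher \cite[Proposition 4.1]{Us10})} There is a map $\sigma:C^\infty([0,1]\times M)\to\R$ such that:
\begin{enumerate}
\item $\sigma(0)=0$ and $\sigma(F)-\sigma(G)\le\int_0^1\max(F_s-G_s)\,ds$.
\item If $F_s$ has mean zero for all $s$, then $\sigma(F)$ depends only on $\tphi_F^1$. If in addition $\pi_2(M)=0$, it depends only on $\phi_F^1$.
\item $\sigma(K)=\max K$ for every slow $K\in C^\infty(M)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c.slow}
Let $F\in C^\infty(M)$ have mean zero and let $K\le F$ be slow. Then $\|\tphi_F^1\|\ge\max K$. If $\pi_2(M)=0$, then $\|\phi_F^1\|\ge\max K$.
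\end{corollary}
\begin{proof}
Let $G$ generate the same element as $F$, normalized to have mean zero at all times. Then
\[
\int_0^1\osc G_s\,ds\ge\int_0^1\max G_s\,ds\ge\sigma(G)=\sigma(F)\ge\sigma(K)=\max K.\qedhere
\]
\end{proof}

\subsection{Integral affine structures}\label{s.affine}
Let $\Gamma\subset GL(n,\Z)\ltimes\R^n$ act freely, properly discontinuously and cocompactly on $\R^n$, and let $B:=\R^n/\Gamma$. We write $p=(J,I)\in\R^{n-1}\times\R$ and assume that the linear parts of all elements of $\Gamma$ fix the last basis vector. Then the \textbf{vertical vector field} $v=\partial/\partial I$ descends to $B$.

Write $q=(y,x)\in\T^{n-1}\times\T$. The group $\Gamma$ acts on $\R^n\times\T^n$ by $(p,q)\mapsto(Ap+b,A^{-T}q)$, preserving the angle $x$ and the form $\sum dJ_i\wedge dy_i+dI\wedge dx$. The quotient $M_B$ is a closed symplectic manifold with universal cover $\R^{2n}$. We denote its projection to $B$ by $u$. For a Hamiltonian $K(u,x)$ the equations of motion are
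\begin{equation}\label{eq.motion}
\dot J=0,\qquad\dot I=-\partial_xK,\qquad\dot x=\partial_IK,\qquad\dot y=\partial_JK .
\end{equation}

\subsection{Lattice free convex bodies}
\begin{theorem}\label{t.flat}
\textup{(Khinchin \cite{Kh48}; see also Kannan \& Lov\'asz \cite{KL88})} There is a constant $w=w(n)$ with the following property. If a convex body in $\R^n$ has no point of $\Z^n$ in its interior, then for some $m\in\Z^n\setminus\{0\}$ the oscillation of $z\mapsto m\cdot z$ on the body is at most $w$.
\end{theorem}

\section{Cuts, action coordinates and the upper bound}\label{s.upper}

\subsection{Strips}
To treat all examples at once, we isolate the part of \eqref{eq.motion} that matters. Let $B$ be a closed manifold with a nowhere vanishing vector field $v$, whose flow we denote by $v^\tau$. The length of an orbit segment is the time needed to traverse it.

\begin{definition}\label{d.strip}
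Let either $X=\T$ and $\delta=\frac12$, or $X=\,]0,16\delta[$ with $\delta>0$. A \textbf{strip} of width $\delta$ over $(B,v)$ is an open set $W\subset M$ with a smooth, proper, surjective map $(u,x):W\to B\times X$ such that the orbits of every Hamiltonian of the form $K(u,x)$ satisfy
\begin{equation}\label{eq.strip}
\dot u=-(\partial_xK)\,v,\qquad\dot x=vK .
\end{equation}
The strip is \textbf{closed} if $X=\T$, in which case $W=M$, and \textbf{open} otherwise.
\end{definition}

By \eqref{eq.motion}, the manifold $M_B$ is a closed strip, and the preimage of an arc under $x$ is an open strip.

\begin{definition}\label{d.ham}
Given a strip and $P,Q\in C^\infty(B)$ with $P\ge0$, set
\[
H_0:=P\cos\frac{\pi x}{\delta}+Q\sin\frac{\pi x}{\delta},\qquad\Theta:=\sqrt{P^2+Q^2}.
\]
The \textbf{Hamiltonian of $(P,Q)$} is $H:=H_0$ if the strip is closed. If it is open, then
\[
H(u,x):=G(u,x)-G(u,x-4\delta),\qquad G:=g\Bigl(\frac{x}{4\delta}\Bigr)H_0,
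\]
extended by zero to $M$. The \textbf{height} $h(c)\in[0,\infty]$ at level $c>0$ is the supremum of the lengths of the orbit segments of $v$ in $\{\Theta\ge c\}$, and is $0$ if this set is empty.
\end{definition}

Note that $|H|\le\Theta$ on $W$ and that $h$ is nonincreasing.

\begin{remark}
On the cover $\R^n\times\T^n$ of $M_B$, the functions $(J,H)$ Poisson commute and $J$ generates a torus action. The reduced spaces are cylinders with area form $dI\wedge dx$. In each of them, the components of $\{H\ge c\}$ correspond to the maximal vertical segments in $\{\Theta\ge c\}$. Their boundaries play the role of the layers of \cite{EHS24}. The part of the cylinder over such a segment has area equal to the length of the segment, so $h(c)$ is the analogue of the height of the affine invariant.
\end{remark}

\subsection{An action coordinate after a cut}
The action $I$ need not be single valued on $B$. After cutting out $\{\Theta<c\}$, we replace it by a function that differs from $I$ by a constant on each remaining orbit segment. The construction is a smooth version of a Rokhlin tower.

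\begin{lemma}\label{l.action}
Let $L>h(c)$. There is $\Psi\in C^\infty(B)$ with $0\le\Psi\le L$ and $v\Psi=1$ on $\{\Theta\ge c\}$.
\end{lemma}
\begin{proof}
Choose a smooth function $\zeta\ge0$ with zero set $\{\Theta\ge c\}$, and set
\[
A(u,\tau):=\int_0^\tau\zeta(v^{-r}(u))\,dr .
\]
Since $L>h(c)$, we have $A(\cdot,L)>0$. By compactness we may rescale $\zeta$ so that $A(\cdot,L)\ge1$. Let $\beta:\R\to[0,1]$ be smooth with $\beta(0)=1$ and $\beta=0$ on $[1,\infty[$, and define
\[
\Psi(u):=\int_0^L\beta(A(u,\tau))\,d\tau .
\]
Then $0\le\Psi\le L$. Since $vA=\zeta(u)-\partial_\tau A$, at a point with $\zeta(u)=0$ we obtain $v\Psi=\beta(A(u,0))-\beta(A(u,L))=1$.
\end{proof}

The flow of $\Psi$ translates the angle $x$, much as in the probes of McDuff \cite{Mc11}.

\begin{corollary}\label{c.shift}
Let $L>h(c)$. Let $Z=\T$ if the strip is closed, and let $Z\subset\,]0,8\delta[$ be compact otherwise. There is $S\in C^\infty(M)$, compactly supported in $W$, with $0\le S\le L$ and
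\[
K\circ\phi_S^{-s}=K(u,x-s)
\]
for all $0\le s\le8\delta$ and all functions $K(u,x)$ supported in $\{\Theta\ge c\}\times Z$.
\end{corollary}
\begin{proof}
Take $S:=\chi(x)\Psi(u)$, where $\chi:X\to[0,1]$ has compact support and equals $1$ near $Z+[0,8\delta]$. By \eqref{eq.strip}, the flow of $S$ satisfies $\dot u=0$ and $\dot x=1$ over $\{\Theta\ge c\}\times(Z+[0,8\delta])$. Hence $\phi_S^s$ maps the part of $W$ over $\{\Theta\ge c\}\times Z$ bijectively onto the part over $\{\Theta\ge c\}\times(Z+s)$, fixing $u$ and adding $s$ to $x$.
\end{proof}

\subsection{The upper bound}
For $c>0$ choose a smooth function $\eta_c:B\to[0,1]$ that vanishes on $\{\Theta\le c\}$ and equals $1$ on $\{\Theta\ge2c\}$. Then
\begin{equation}\label{eq.cut}
|H-\eta_cH|\le2c .
\end{equation}

\begin{proposition}\label{p.upper}
For all $t,c>0$ we have $\|\phi_H^t\|\le4tc+8\delta\,h(c)$.
\end{proposition}
\begin{proof}
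We may assume that $h(c)$ is finite. Let $L>h(c)$. If the strip is closed, put $K:=\frac12\eta_cH$ and $s:=\delta$. If it is open, put $K:=\eta_cG$ and $s:=4\delta$. Let $\psi:=\phi_S^s$ be given by Corollary \ref{c.shift}, so that $\|\psi\|\le4\delta L$.

In both cases $\eta_cH=K-K\circ\psi^{-1}$, and the two terms Poisson commute. Indeed, in the first case $K\circ\psi^{-1}=-K$, and in the second case the supports are disjoint. Therefore
\[
\phi^t_{\eta_cH}=\phi_K^t\,\psi\,(\phi_K^t)^{-1}\psi^{-1},
\]
which has norm at most $8\delta L$ by \eqref{eq.comm}. By \eqref{eq.lip} and \eqref{eq.cut} we get $\|\phi_H^t\|\le4tc+8\delta L$. Now let $L\to h(c)$.
\end{proof}

\section{Lower bounds}\label{s.lower}

\subsection{Intuition}
Over an orbit segment of length $L$ in $\{\Theta\ge c\}$, the reduced space contains a disc of area comparable to $\delta L$ on which $tH\gtrsim tc$. Such a disc supports a slow function of size $\min(tc,\delta L)$, as in the theory of the Hofer--Zehnder capacity \cite{HZ94}. To stay below $tH$ everywhere, we let this function drop to a large negative constant away from a band around the crest of $H$. The drop creates fast orbits, but they run along $v$ and are never closed and contractible.

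\subsection{Test Hamiltonians}
We keep the notation of Definition \ref{d.ham}. Let $N$ be four times the maximum of $|g'|$ and $|g''|$.

\begin{definition}
A \textbf{test function} of length $L$ at level $c$ is a smooth function $\kappa:B\to[0,1]$ with maximum $1$, supported in $\{\Theta\ge c\}$, such that $|v\kappa|\le N/L$ and $|v(v\kappa)|\le N/L^2$.
\end{definition}

Fix such a $\kappa$ and numbers $t,\varepsilon,R>0$. Let $F\in C^\infty(M)$ agree with $H_0$ on all of $M$ if the strip is closed, and on $\{\delta\le x\le3\delta\}$ if it is open. Since $P+\varepsilon>0$, the function
\[
\varphi:=\frac{\delta}{\pi}\arctan\frac{Q}{P+\varepsilon}
\]
is smooth on $B$, and $|\varphi|<\delta/2$. We set $x':=x-\varphi(u)-\frac32\delta$. By the chain rule, \eqref{eq.strip} remains valid in the variables $(u,x')$.

We call $\{0\le x'\le\delta\}$ the \textbf{band}. In an open strip it is contained in $\{\delta\le x\le3\delta\}$. On the band we have
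\begin{equation}\label{eq.band}
F+\varepsilon\ \ge\ H_0+\varepsilon\cos\frac{\pi x}{\delta}\ =\ \sqrt{(P+\varepsilon)^2+Q^2}\,\sin\frac{\pi x'}{\delta}\ \ge\ \Theta\sin\frac{\pi x'}{\delta}.
\end{equation}
Put $\Lambda:=1+t\max|F|$, $\lambda(x'):=g(x'/\delta)$ and $\mu(x'):=g(2x'/\delta-\frac12)$. Note that $\mu$ is supported in $]\delta/4,3\delta/4[$, where $\lambda=1$. Define the smooth function
\begin{equation}\label{eq.K}
K:=R\,\kappa(u)\mu(x')-\Lambda\,(1-\lambda(x'))
\end{equation}
on the band, and $K:=-\Lambda$ on the rest of $M$.

\begin{lemma}\label{l.test}
There is a universal constant $a_0\in\,]0,\frac12]$ such that the following hold for $R:=a_0\min(tc,\delta L)$.
\begin{enumerate}
\item $\max K=R$ and $K-t\varepsilon\le tF$.
\item Every point with $K=0$ is critical. Near a point with $K<0$, the function $K$ is constant or depends only on $x'$.
\item Along an orbit in $\{K>0\}$, write $u=v^{I}(u_0)$ with $\dot I=-\partial_{x'}K$. If $(I,x')$ is periodic with period at most $1$, then it is constant.
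\end{enumerate}
\end{lemma}
\begin{proof}
(1) The value of the maximum is clear, and so is the inequality outside of the band. On the band, $K\le R\kappa\mu$. By \eqref{eq.band} we have $F+\varepsilon\ge0$ there, and $F+\varepsilon\ge c/2$ on the support of $\kappa\mu$. Since $R\le tc/2$, the inequality follows.

(2) If $K=0$, then $\kappa\mu=0$ and $\lambda=1$. These are the minimum of $\kappa\mu$ and the maximum of $\lambda$, so $dK=0$. If $K<0$ at a point of the band, then $\lambda<1$, so $\mu$ vanishes nearby.

(3) On $\{K>0\}$ we have $K=R\kappa\mu$. Set $\bar\kappa(r):=\kappa(v^{Lr}(u_0))$ and $\bar\mu(r):=\mu(\delta r)$. By \eqref{eq.strip}, the curve $z=(I/L,x'/\delta)$ solves
\[
\dot z=\frac{R}{\delta L}\bigl(-\bar\kappa(z_1)\bar\mu'(z_2),\ \bar\kappa'(z_1)\bar\mu(z_2)\bigr).
\]
The $C^2$-norms of $\bar\kappa$ and $\bar\mu$ are universally bounded, and $R/(\delta L)\le a_0$. So for small $a_0$ this vector field has Lipschitz constant at most $\frac12$. If $z$ has period at most $1$, then $\dot z$ has mean zero over a period, and hence $\max|\dot z|\le\max|\ddot z|\le\frac12\max|\dot z|$. Thus $z$ is constant (compare Yorke \cite{Yo69}).
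\end{proof}

\subsection{The lower bound on $M_B$}
\begin{proof}[Proof of Theorem \ref{t.formula}]
The upper bound is Proposition \ref{p.upper} with $\delta=\frac12$. For the lower bound, let $c>0$ and $0<L<h(c)$.

\emph{Step 1: There is a test function of length $L$ at level $c/2$.} Choose $u_0$ with $\Theta(v^\tau(u_0))\ge c$ for $0\le\tau\le L$. Let $\rho\ge0$ be a smooth function with $\rho(u_0)>0$, whose support is so small that $v^\tau$ maps it into $\{\Theta\ge c/2\}$ for $0\le\tau\le L$. The function
\[
\kappa_0(u):=\int_\R g(\tau/L)\,\rho(v^{-\tau}(u))\,d\tau
\]
is nonzero and supported in $\{\Theta\ge c/2\}$. Differentiating $j$ times along $v$ replaces $g$ by $L^{-j}g^{(j)}$ in the integral. For $j=1,2$ we have
\[
|g^{(j)}(r)|\le\tfrac N4\bigl(g(r+\tfrac14)+g(r-\tfrac14)\bigr).
\]
So the $j$-th derivative of $\kappa_0$ along $v$ is bounded by
\[
\tfrac N4L^{-j}\bigl(\kappa_0\circ v^{L/4}+\kappa_0\circ v^{-L/4}\bigr)\le NL^{-j}\max\kappa_0 .
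\]
Hence $\kappa:=\kappa_0/\max\kappa_0$ is a test function.

\emph{Step 2: The function $K$ built from $\kappa$ and $F=H$ is slow.} A contractible orbit of period at most $1$ lifts to a closed orbit in $\R^{2n}$. We use Lemma \ref{l.test}. If $K=0$ along the orbit, it is constant. If $K<0$, then $x'$ is constant and so is $\dot I=-\partial_{x'}K$. This constant must vanish, so $dK=0$. If $K>0$, then $(I,x')$ is constant. By \eqref{eq.motion}, $J$, $I$, $x$ and $\dot y$ are then constant. Since the lift is closed, $\dot y=0$.

\emph{Step 3: Conclusion.} The function $H$ has mean zero on every fiber of $u$, and $\pi_2(M_B)=0$. Apply Corollary \ref{c.slow} to $K-t\varepsilon\le tH$, and let $\varepsilon\to0$ and $L\to h(c)$. This gives
\[
\|\phi_H^t\|\ge\tfrac{a_0}{2}\min(tc,h(c))\qquad\text{for all }c>0 .
\]
If $E(t)>0$, take $c:=E(t)/(2t)$. Then $h(c)\ge E(t)-tc=E(t)/2$, and the theorem follows with $a=a_0/4$.
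\end{proof}

\subsection{The lower bound in the presence of an open strip}
In a general manifold, loops in a strip may be contractible, and $\sigma$ need not descend to $\Ham(M,\omega)$. We overcome the first problem by a special choice of test function and the second by passing to a commutator.

\begin{definition}
A strip is \textbf{aperiodic} if, for every $\varphi\in C^\infty(B)$, the Hamiltonian $x-\varphi(u)$ has no closed orbit in $W$.
\end{definition}

By \eqref{eq.strip}, this holds whenever $v$ has no closed orbit.

\begin{proposition}\label{p.local}
Let $H$ be the Hamiltonian of $(P,Q)$ in an aperiodic open strip $W$, and assume that $h$ is finite at all levels. Let $\xi:B\to\T$ be smooth, with $v\xi$ equal to a constant $\nu\ne0$, and suppose that $\Theta\ge c$ on $\xi^{-1}([\frac14,\frac34])$. Then every $\hat H\in C^\infty(M)$ that agrees with $H$ on $W$ satisfies
\[
\|\phi_{\hat H}^t\|\ge\frac{a_0}{2}\min\Bigl(tc,\frac{\delta}{|\nu|}\Bigr).
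\]
\end{proposition}
\begin{proof}
Let $H'(u,x):=H(u,x-8\delta)$, $F:=H-H'$ and $H_1:=\hat H-H$. The functions $H$ and $H'$ have disjoint compact supports in $W$, and $H_1$ vanishes on $W$. So all three Poisson commute.

\emph{Step 1: $F$ has mean zero and $\|\tphi_F^t\|\le2\|\phi_{\hat H}^t\|$.} Let $c'>0$, let $S$ be given by Corollary \ref{c.shift} at level $c'$, and put $\psi:=\phi_S^{8\delta}$ with lift $\tilde\psi$. Then $(\eta_{c'}H)\circ\psi^{-1}=\eta_{c'}H'$ and $H_1\circ\psi^{-1}=H_1$. By \eqref{eq.cut},
\[
|\hat H\circ\psi^{-1}-(H_1+H')|\le4c' .
\]
Since $\psi$ preserves volume and $c'$ is arbitrary, $F$ has mean zero. Moreover, by \eqref{eq.lip}, the commutator
\[
\tphi_{\hat H}^t\,\tilde\psi\,(\tphi_{\hat H}^t)^{-1}\tilde\psi^{-1}=\tphi_{\hat H}^t\,(\tphi^t_{\hat H\circ\psi^{-1}})^{-1}
\]
is at distance at most $8tc'$ from $\tphi^t_{H_1+H}(\tphi^t_{H_1+H'})^{-1}=\tphi_F^t$. The fundamental group of $\Ham(M,\omega)$ is central in the universal cover, so the commutator is the same for every lift of $\phi_{\hat H}^t$. By \eqref{eq.comm}, its norm is therefore at most $2\|\phi_{\hat H}^t\|$. Now let $c'\to0$.

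\emph{Step 2: $\|\tphi_F^t\|\ge a_0\min(tc,\delta/|\nu|)$.} Regard $\xi$ as taking values in $[0,1[$. Then $\kappa:=g(2\xi-\frac12)$ is a test function of length $1/|\nu|$ at level $c$. The function $F$ agrees with $H_0$ on $\{\delta\le x\le3\delta\}$, so we may form $K$ as in \eqref{eq.K}. We claim that every orbit of $K$ of period at most $1$ is constant.

On $\{K\le0\}$ this follows from Lemma \ref{l.test}(2) and aperiodicity. Along a closed orbit in $\{K>0\}$, the function $\xi=\xi(u_0)+\nu I$ stays in $]\frac14,\frac34[$, so $I$ is periodic. By Lemma \ref{l.test}(3), both $I$ and $x'$ are constant, that is, $\partial_{x'}K=0$ and $vK=\nu\,\partial_\xi K=0$. As $K$ depends only on $(\xi,x')$, we get $dK=0$.

So $K$ is slow. Apply Corollary \ref{c.slow} to $K-t\varepsilon\le tF$ and let $\varepsilon\to0$.
\end{proof}

\section{Hofer growth on tori}\label{s.tori}

\subsection{The height as a Diophantine quantity}
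The torus $(\T^{2n},\omega_\alpha)$ of \eqref{eq.omega} is $M_B$ for $B=\T^n$, with the affine coordinates $I=u_1$ and $J(u)=(u_i-\alpha_iu_1)_{i\ge2}$. In the coordinates $u$, the vertical vector field is $v=(1,\alpha_2,\dots,\alpha_n)$.

\begin{definition}
The function $\Theta$ has \textbf{transversal order} $b>0$ if there is a constant $C$ with
\begin{align*}
\Theta(u)&\ge C^{-1}|J(u)|^b&&\text{for all }u\in[-\tfrac12,\tfrac12]^n,\\
\Theta(0,J)&\le C|J|^b&&\text{for all }J\in\R^{n-1}.
\end{align*}
\end{definition}

Let $\mathcal M:=\{m\in\Z^n\setminus\{0\}:|m\cdot v|\le\frac14\}$, which is nonempty by Dirichlet's theorem. With the convention $1/0=\infty$, define
\[
D(t):=\sup_{m\in\mathcal M}\ \min\Bigl(\frac{t}{|m|^b},\frac1{|m\cdot v|}\Bigr).
\]
For $t\ge1$ we have $0<D(1)\le D(t)\le t$.

\begin{proposition}\label{p.dioph}
If $\Theta$ has transversal order $b$, then $E(t)\asymp D(t)$. Moreover, for every $m\in\mathcal M$,
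\begin{equation}\label{eq.char}
\Theta(u)\ge c_m:=C^{-1}(8|m|)^{-b}\qquad\text{whenever }m\cdot u\in[\tfrac14,\tfrac34]+\Z .
\end{equation}
\end{proposition}
\begin{proof}
To prove \eqref{eq.char}, we may assume that $u\in[-\frac12,\frac12]^n$. Since $u=u_1v+(0,J(u))$, we have
\[
\tfrac14\le|m\cdot u|\le|u_1|\,|m\cdot v|+|m|\,|J(u)|\le\tfrac18+|m|\,|J(u)| .
\]
So $|J(u)|\ge1/(8|m|)$, which gives \eqref{eq.char}.

It follows that $h(c_m)\ge1/(2|m\cdot v|)$. Since $h$ is nonincreasing, $E(t)\ge\min(tc_m,h(c_m))$. Taking the supremum over $m$, we get $E\gtrsim D$.

For the converse let $t\ge1$. With $w$ from Theorem \ref{t.flat}, set
\[
L:=w\,(2D(t)+4),\qquad r:=w\,(D(t)/t)^{1/b}\le w .
\]
Suppose that an orbit segment of length $L$ in $\R^n$ has distance at least $r$ from $\Z^n$. Theorem \ref{t.flat}, applied to its closed $r$-neighborhood, gives $m\ne0$ with $L|m\cdot v|+2r|m|\le w$. Then $m\in\mathcal M$, $1/|m\cdot v|>D(t)$ and $t/|m|^b\ge2^bD(t)$. This contradicts the definition of $D(t)$.

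So every orbit segment of length $L$ contains a point which, modulo $\Z^n$, satisfies $|u|<r$. Within time $r$, forwards or backwards, its orbit passes through $(0,J(u))$. There $\Theta<C'r^b$, with $C'$ depending only on $C$, $b$ and $\alpha$. Hence $h(C'r^b)\le L+2r$, and
\[
E(t)\le C'w^bD(t)+L+2w\lesssim D(t).\qedhere
\]
\end{proof}

\begin{lemma}\label{l.D}
Let $\theta:=(n-1)/(n-1+b)$.
\begin{enumerate}
\item $D(t)\gtrsim t^\theta$ for every $\alpha$.
\item If $\alpha$ is nonresonant, then $D(t)=o(t)$. Otherwise $D(t)\asymp t$.
\item If $\alpha_i=2^{(i-1)/n}$, then $D(t)\asymp t^\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Dirichlet's theorem, for large $s$ there is $m\in\mathcal M$ with $|m|\lesssim s$ and $|m\cdot v|\le s^{-(n-1)}$. Take $s=t^{1/(n-1+b)}$.

(2) If $\alpha$ is nonresonant, then for each $s$ the vectors with $|m|\le s$ contribute a bounded amount to $D(t)$, and the others contribute at most $t/s^b$. If $m\cdot v=0$ for some $m\neq0$, then $D(t)\ge t/|m|^b$.

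(3) For $m\ne0$, the number $m\cdot v$ is a nonzero algebraic integer in $\Q(2^{1/n})$, whose conjugates are $O(|m|)$. Its norm is a nonzero integer, so $1/|m\cdot v|=O(|m|^{n-1})$. Finally, $\min(t/|m|^b,|m|^{n-1})\le t^\theta$.
\end{proof}

\subsection{Examples}
\begin{proof}[Proof of Theorem \ref{t.main}]
Here $n=2$ and $J(u)=u_2-\sqrt2\,u_1$. On the square $[-\frac12,\frac12]^2$ we have
\[
P\ge4|u|^2,\qquad Q=2\pi J(u)+O(|u|^3).
\]
Hence $|J(u)|$ is bounded by a multiple of $P+|Q|\le2\Theta$. The other inequality in the definition of transversal order $1$ holds because $P$ and $Q$ are Lipschitz and vanish at the origin. By Theorem \ref{t.formula}, Proposition \ref{p.dioph} and Lemma \ref{l.D}(3) with $b=1$, we obtain $\|\phi_H^t\|\asymp\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tori}]
Now $Q=0$, and $\Theta=P$ is comparable to $|u|^{2k}$ on $[-\frac12,\frac12]^n$. So $\Theta$ has transversal order $b=2k$, and $\|\phi_H^t\|\asymp D(t)$. Statements (1) and (2) follow from Lemma \ref{l.D}. The exponent $p/q$ is obtained for $n=2p+1$ and $k=q-p$.

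For (3), let $U_j$ be the set of $\alpha$ for which there are $t\ge j$ and $m\ne0$ with
\[
|m\cdot v|<\tfrac14,\qquad j\gamma(t)\,|m\cdot v|<1,\qquad j\gamma(t)\,|m|^b<t .
\]
This set is open. It contains $\Q^{n-1}$, because $\gamma(t)=o(t)$. By Baire's theorem, $\bigcap_jU_j$ contains a nonresonant $\alpha$, and for this $\alpha$ we have $\limsup D(t)/\gamma(t)=\infty$.
\end{proof}

\section{Hofer growth on other closed manifolds}\label{s.other}

\subsection{An example with integral symplectic class}
Here the height is made unbounded by monodromy. The relevant shear is the one that appears around focus-focus values and flaps in \cite{VN07,EHS24}.

\begin{proof}[Proof of Theorem \ref{t.other}(1)]
Let $\Gamma$ consist of the maps
\[
(J_1,J_2,I)\mapsto(J_1+i,\ J_2+kJ_1+j,\ I+k),\qquad i,j,k\in\Z,
\]
and let $B=\R^3/\Gamma$. A deck transformation $(p,q)\mapsto(Ap+b,A^{-T}q+l)$ of $\R^6\to M_B$ has $b,l\in\Z^3$. It changes the primitive $p\cdot dq$ of $\omega$ by the differential of the function $b\cdot A^{-T}q$. The coboundary of this family of functions is a group cocycle representing $\pm[\omega]$. Its values are of the form $b\cdot A^{-T}l'$ with $l'\in\Z^3$, so $[\omega]$ is integral.

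On the open subset $\{|J_1|<\frac12\}$ of $B$, the function $\xi:=J_1I-J_2\in\T$ is well defined, and $v\xi=J_1$. Take
\[
P:=0,\qquad Q:=g(J_1+\tfrac12)\,J_1\sin^2\pi\xi,
\]
extended by zero. On $\{\Theta\ge c\}$ we have $|J_1|\ge c$ and $\xi\ne0$, so $h(c)\le1/c$. For $c\le\frac18$, the segments with $J_1=2c$ and $\xi\in[\frac14,\frac34]$ show that $h(c)\ge1/(4c)$. Thus $E(t)\asymp\sqrt t$, and Theorem \ref{t.formula} applies.
\end{proof}

\subsection{The K3 surface}
\begin{proof}[Proof of Theorem \ref{t.other}(2)]
Consider the torus of Theorem \ref{t.main} and its symplectic involution $-\mathrm{id}$. The set $\{\frac18\le x\le\frac38\}$ is disjoint from its image, so it embeds into the smooth part of the quotient. Resolve the $16$ singular points of the quotient by symplectic cuts (Lerman \cite{Le95}) in small neighborhoods that avoid this set. The result is a symplectic form on the Kummer K3 surface $M$.

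After translating $x$, we obtain an open strip of width $\delta=\frac1{64}$ in $M$ over $(\T^2,v)$, where $v=(1,\sqrt2)$. It is aperiodic since $v$ has no closed orbit. Let $H$ be the Hamiltonian of the pair $(P,Q)$ from Theorem \ref{t.main} in this strip. Proposition \ref{p.upper} gives $\|\phi_H^t\|\lesssim E(t)\asymp\sqrt t$.

The height is finite at all levels, since $h(c)=\infty$ would imply $E(t)\ge tc$. By \eqref{eq.char}, Proposition \ref{p.local} applies to $\xi=m\cdot u$ and $c=c_m$ for each $m\in\mathcal M$. Taking the supremum over $m$ yields $\|\phi_H^t\|\gtrsim D(t)\asymp\sqrt t$.
\end{proof}

\subsection{Slow growth in the presence of a Zehnder collar}
\begin{proof}[Proof of Theorem \ref{t.slow}]
Let $(z,x)$ be the coordinates of the collar $\T^{2n-1}\times\,]0,\ell[$. Then $X_x=-\Omega$ for a constant vector $\Omega\in\R^{2n-1}$ that is not a multiple of an integer vector. Hence the numbers $m\cdot\Omega$ with $m\in\Z^{2n-1}$ are dense in $\R$. For each $k\ge1$ choose $m_k$ with
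\[
4^{-k}\le\nu_k:=m_k\cdot\Omega\le3\cdot4^{-k}.
\]

\emph{Step 1: The strips.} Put $\delta_k:=2^{-k}\delta_0$ with $\delta_0:=\ell/64$. Choose disjoint open intervals of lengths $16\delta_k$ in a compact part of $]0,\ell[$, and let $W_k$ be their preimages under $x$. With $\xi:=m_k\cdot z$ and a translate of $x$, the set $W_k$ is an open strip of width $\delta_k$ over $(\T,\nu_k\partial_\xi)$.

This strip is aperiodic. Indeed, the vector field of $x-\varphi(\xi)$ is $X_x-\varphi'(\xi)X_\xi$, where $X_x$ and $X_\xi$ are constant. Along a closed orbit of period $\tau$, the function $\xi$ moves with constant nonzero speed and returns to its initial value. So $\varphi'(\xi)$ integrates to zero over the period. Then $\tau\Omega$ is an integer vector, which is impossible.

\emph{Step 2: The Hamiltonian.} For $k$ larger than some $k_0$, define $t_k$ by $\gamma(t_k)=2^k$, and put $\beta_k:=2^k/t_k$. By concavity, $\beta_k$ is nonincreasing. The meaning of ``slowly enough'' is that
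\begin{equation}\label{eq.slowenough}
\beta_k\,(|m_k|+2^k)^j\to0\quad\text{as }k\to\infty,\qquad\text{for every }j\geq0 .
\end{equation}
This holds as soon as $t_k\ge(|m_k|+2^k)^k$ for large $k$. Let $H_k$ be the Hamiltonian of $(P,Q)=(\beta_k\sin^2\pi\xi,0)$ in $W_k$. The supports of the $H_k$ are disjoint, so by \eqref{eq.slowenough} the sum $H:=\sum_{k>k_0}H_k$ is smooth.

\emph{Step 3: The growth.} In $W_k$ the height is at most $1/\nu_k\le4^k$ at all levels. Letting $c\to0$ in Proposition \ref{p.upper}, we get $\|\phi_{H_k}^t\|\le8\delta_02^k$ for all $t>0$. The $H_k$ Poisson commute, so for $t_k\le t\le t_{k+1}$ we find, using \eqref{eq.lip},
\[
\|\phi_H^t\|\le\sum_{j\le k}8\delta_02^j+2t\beta_{k+1}\le(16\delta_0+4)\,2^k .
\]
On the other hand, Proposition \ref{p.local} in $W_k$, with $c=\beta_k/2$, gives
\[
\|\phi_H^t\|\ge\frac{a_0}2\min\Bigl(\frac{t\beta_k}{2},\frac{\delta_k}{\nu_k}\Bigr)\ge\frac{a_0}2\min\Bigl(\frac12,\frac{\delta_0}3\Bigr)\,2^k .
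\]
Since $2^k\le\gamma(t)\le2^{k+1}$, this proves $\|\phi_H^t\|\asymp\gamma(t)$.

\emph{Step 4: Tori.} Let $\omega$ be a constant symplectic form on $\T^{2n}$. Suppose that the isomorphism $\omega^{-1}$ sends every rational covector to a multiple of a rational vector. Applying this to the elements of a rational basis and to their sum shows that $\omega$ is a multiple of a rational form. So if it is not, some primitive integer covector generates a flow without closed orbits, and its level sets form a Zehnder collar.

For the torus of Theorem \ref{t.main} we have $\Omega=(1,\sqrt2,0)$. We may take for $\nu_k$ a power of $\sqrt2-1$, and then $|m_k|=O(4^k)$. If $\gamma(t)=t^{o(1)}$, then $(\log t_k)/k\to\infty$, so \eqref{eq.slowenough} holds.
\end{proof}

\end{document}
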